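\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\wE}{\widehat E}
\newcommand{\ba}{\mathbf a}
\newcommand{\DD}{\mathfrak D}
\newcommand{\NN}{\mathsf N}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\anti}{\mathrm{anti}}

\title{The $\Phi^4$ model on spaces of spectral dimension less than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The expansions of arbitrary order used to solve singular stochastic partial differential equations, in regularity structures and in paracontrolled calculus alike, are built on Taylor polynomials. We construct the $\Phi^4$ model without them, in the full subcritical regime, on any finite measure space with a symmetric heat semigroup of sub-Gaussian type and spectral dimension $2<\nu<4$. A mass counterterm suffices. For every coupling constant, the regularized Langevin dynamics converge globally in time and the regularized Gibbs measures converge to a non-Gaussian measure. This covers fractals of every spectral dimension between two and four, and three-dimensional operators with bounded measurable coefficients.
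\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a standard Borel space with a finite nonzero measure $dx$, and let $L$ be a self-adjoint operator on $L^2(E)$ such that $1-L$ generates a sub-Markov semigroup. Set $P_t=e^{-tL}$ and $\LL=\partial_t+L$. The following assumption is in force throughout.

\medskip
\noindent\textbf{Assumption (A) --} \emph{There are $2<\nu<4$ and a bounded symmetric measurable function $\rho\geq0$ on $E^2$, with $\rho(x,z)\lesssim\rho(x,y)+\rho(y,z)$, such that $P_t$ has a kernel $p_t$ and, for all $r,t,N>0$ and all $f$ in the domain of $L$,}
\begin{align}
\big|\{y\,;\,\rho(x,y)\leq r\}\big|&\lesssim r^{\nu/2},\tag{A1}\\
p_t(x,y)&\lesssim_N t^{-\nu/2}\big(1+\rho(x,y)/t\big)^{-N},\tag{A2}\\
\iint_{\rho\leq r}\big(f(x)-f(y)\big)^2dxdy&\lesssim r^{1+\nu/2}\langle f,Lf\rangle.\tag{A3}
\end{align}

The number $\nu$ is the spectral dimension. Since $\iint p_t(x,y)(f(x)-f(y))^2\leq2t\langle f,Lf\rangle$, condition (A3) holds as soon as $p_t\gtrsim t^{-\nu/2}$ on $\{\rho\leq ct\}$ for $t\leq1$. So Assumption (A) holds on every compact Ahlfors regular space with two-sided sub-Gaussian heat kernel bounds and $2<2d_h/d_w<4$, with $\rho=d^{d_w}$. Here $d_h$ and $d_w$ are the Hausdorff and walk dimensions. For a product of such spaces one adds the functions $\rho$ and the exponents $\nu$. Here are some examples.
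\begin{itemize}
\item[--] If $S$ is the Sierpi\'nski gasket \cite{BP}, the spaces $S^2$, $S\times\mathbb T^2$ and $S^2\times\mathbb T$ have $\nu\approx2.73$, $3.37$ and $3.73$.
\item[--] Laakso spaces \cite{Laakso} realize every value of $\nu$.
\item[--] The operator $1-\nabla\cdot a\nabla$, with $a$ symmetric, bounded, uniformly elliptic and only measurable, has $\nu=3$ on $\mathbb T^3$. The same holds with Dirichlet conditions on an arbitrary bounded open subset of $\RR^3$; there (A2) follows from Aronson's bound \cite{Aronson} and (A3) by extending $f$ by zero.
\end{itemize}

By (A2), $L$ has an orthonormal basis of eigenfunctions $e_k$, with eigenvalues $\ell_k\geq1$ such that $\|e_k\|_\infty\lesssim\ell_k$ and $\sum\ell_k^{-2}<\infty$. We write $u_k=\langle u,e_k\rangle$, and $\mathcal H$ for the Hilbert space with squared norm $\sum\ell_k^{-5}u_k^2$.

\subsection{The dynamical $\Phi^4$ model.}
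Fix $\lambda>0$ and let $\xi$ be a space-time white noise on $\wE=\RR\times E$. For $0<\eps<1$ and $c_\eps\in L^\infty(E)$ consider the equation
\begin{equation}\label{EqMain}
\LL u=P_\eps\Big(-\lambda(P_\eps u)^3+c_\eps P_\eps u\Big)+\sqrt2\,\xi.
\end{equation}
It has global solutions for fixed $\eps$. The limit equation is subcritical exactly when $\nu<4$, and the order of the expansion needed to describe its solutions tends to infinity as $\nu$ tends to $4$.

\begin{thm}\label{ThmMain1}
There are deterministic functions $c_\eps\in L^\infty(E)$, polynomial in $\lambda$, and stationary adapted processes $Z_\eps$, polynomial in $\xi$, with the following properties as $\eps\to0$.
\begin{enumerate}
\item[(i)] For all $k$ and $\psi\in C_c^\infty(\RR)$, the variable $\int\psi(t)\langle Z_\eps(t),e_k\rangle dt$ converges in probability.
\item[(ii)] Let $u_\eps$ solve \eqref{EqMain} with $u_\eps(0)=Z_\eps(0)+v_0$. For every $T>0$, the function $u_\eps-Z_\eps$ converges in probability in $L^\infty([0,T]\times E)$, uniformly for $v_0$ in bounded subsets of $L^\infty(E)$. The limit $v$ is a locally Lipschitz function of $v_0$ and
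$$
\|v(t)\|_\infty\leq Ct^{-1/2}+C_T\qquad(0<t\leq T),
$$
where the constant $C$ and the random variable $C_T$ do not depend on $v_0$, and $C_T$ has moments of all orders.
\end{enumerate}
\end{thm}

The process $Z_\eps$ is a truncated Picard series, given in \eqref{EqZ}. The function $c_\eps$ is given in \eqref{EqCounter}. It is built from the semigroup alone, so it is constant when $(E,L)$ is homogeneous.

\subsection{The $\Phi^4$ measure.}
Let $\mu_{\rm free}$ be the centred Gaussian measure on $\mathcal H$ with covariance $L^{-1}$. Equation \eqref{EqMain} is reversible for the probability measure
$$
\mu_\eps(du)\propto\exp\Big(-\int_E\Big\{\frac\lambda4(P_\eps u)^4-\frac{c_\eps}2(P_\eps u)^2\Big\}dx\Big)\mu_{\rm free}(du).
$$

\begin{thm}\label{ThmMain2}
With the functions $c_\eps$ of Theorem \ref{ThmMain1}, the measures $\mu_\eps$ converge weakly on $\mathcal H$ as $\eps\to0$. The limit $\mu$ is not Gaussian, and its coordinates have quartic tails:
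\begin{equation}\label{EqTails}
\int e^{yu_k}\mu(du)\leq2\exp\big(C\ell_k(|y|+|y|^{4/3})\big)\qquad(y\in\RR).
\end{equation}
\end{thm}

The whole family converges, and there is no smallness condition on $\lambda$. We do not treat infinite volume, heat kernels with polynomial tails, or regularizations other than \eqref{EqMain}.

\subsection{Expansions without polynomials.}
Bailleul \& Moench \cite{BM} proved that iterated paraproducts on $\RR^d$ have local expansions governed by one universal regularity structure. This completed the correspondence \cite{BH} between paracontrolled calculus \cite{GIP,BB19} and regularity structures \cite{Hairer}, and it led Bruned \& Moench \cite{BrM} to a paracontrolled ansatz of arbitrary order. These expansions are indexed by polynomial weights and generalized derivatives. Yet one aim of paracontrolled calculus, since Bailleul \& Bernicot's work \cite{BB16}, has been to reach spaces where a semigroup is the only available structure. Such spaces have no useful algebra of smooth functions: on the gasket, the square of a nonconstant function in the domain of the Laplacian is never in that domain \cite{BST}. Theorems \ref{ThmMain1} and \ref{ThmMain2} show that an analysis at all orders is possible there nonetheless.

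The closest earlier result is due to Chen \& Yang \cite{CY}, who treat polynomial interactions on sub-Gaussian spaces when Wick renormalization suffices. For $\Phi^4$ they obtain local solutions for $\nu<14/5$, and global solutions and an invariant measure for $\nu<8/3$. In both cases they need a further condition on the H\"older exponent of the heat kernel. Field theories on fractals were considered earlier by Eyink \cite{Eyink}. Beyond the Wick regime, $\Phi^4_3$ was constructed on smooth manifolds in \cite{BDFT,HS}, and equations with regular variable coefficients are renormalized in \cite{BSS}. On flat space, dimensions between $3$ and $4$ have been simulated with a coloured noise \cite{BCCH,CMW} or a fractional Laplacian \cite{DGR,EW}. In dimension $4$ the lattice model is trivial \cite{ADC}.

As in Section 2 of \cite{BM}, we describe a distribution by a sequence of functions indexed by dyadic scales. The relation between consecutive scales comes from the renormalization group approach of Kupiainen \cite{Kupiainen}. The truncated effective nonlinearity and the induction on its cumulants are discrete versions of Duch's method \cite{Duch}. The comparison of large solutions with the noiseless equation follows an idea of Chevyrev \& Gubinelli \cite{CG}, and the use of tilted measures for tail bounds follows Hairer \& Steele \cite{HSt}.

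The main new point is what replaces Taylor's formula in the renormalization. The divergent terms are two-point kernels, and they must be approximated by multiplication operators with an accuracy of almost two derivatives. For a \emph{symmetric} kernel this follows from the energy inequality (A3). The kernels produced by the scale decomposition are not symmetric. We control their antisymmetric part at time scale $\tau$ by comparison with the same equation with an additional mass of order $1/\tau$. That equation has no larger scale, and its reversibility gives an exact symmetry.

\medskip
\noindent\textbf{Organisation of the article.} Section \ref{SecKernels} introduces the smoothing operators and proves the estimate on symmetric kernels. Section \ref{SecLocal} contains the deterministic local solution theory, and Section \ref{SecRenorm} the stochastic estimates that it requires. Theorem \ref{ThmMain1} is proved in Section \ref{SecGlobal} and Theorem \ref{ThmMain2} in Section \ref{SecMeasure}. The appendix recalls standard facts about \eqref{EqMain} and proves two lemmas.

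\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item[--] We set $\tau_j=2^{-j}$ for $j\geq0$, and define $j_\eps$ by $\tau_{j_\eps+1}<\eps\leq\tau_{j_\eps}$.
\item[--] We set $\kappa=2-\nu/2\in(0,1)$ and $Q=1+\nu/2=3-\kappa$. We fix irrational numbers $\gamma,\bar\gamma$ and an integer $n_0$, and define $\alpha,\bar\alpha$, so that
$$
\kappa/2<\gamma<\bar\gamma<\kappa,\qquad n_0\gamma\geq2,\qquad\alpha=\frac{1-\gamma}2,\qquad\bar\alpha=\frac{1-\bar\gamma}2.
$$
\item[--] $\|\cdot\|$ is the supremum norm, $\|\cdot\|_I$ is that norm on $I\times E$, and $\|f\|_1=\int\|f(t)\|dt$. Bounds on functions and kernels hold almost everywhere on $E$.
\item[--] Implicit constants never depend on $\eps$, on the scales, or on the mass $M$ of Section \ref{SecRenorm}. We often omit the index $\eps$.
\end{itemize}

\section{Smoothing operators and local expansion of kernels}\label{SecKernels}

We decompose $\LL^{-1}$ into scales in Section \ref{SubSmoothing} and introduce a notion of size for kernels in Section \ref{SubSize}. Section \ref{SubGain} contains the only use of (A3).

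\subsection{Smoothing operators.}\label{SubSmoothing}
For a measure or a density $a$ on $[0,\infty)$ set
$$
\big(T(a)f\big)(t)=\int_0^\infty P_rf(t-r)\,a(dr).
$$
One has $T(a)T(b)=T(a*b)$, and $G:=T(dr)$ is the inverse of $\LL$. When $a$ is a probability, $T(a)$ is a contraction for $\|\cdot\|$ and $\|\cdot\|_1$, and $G(1-T(a))$ has density $r\mapsto a((r,\infty))$. Define
$$
B_j=T\big(\tau_j^{-1}\mathbf 1_{[\tau_j,2\tau_j]}\big),\qquad B_{i,j}=B_i\cdots B_{j-1},\qquad K_j=\prod_{i\geq j}B_i,
$$
with $B_{j,j}=1$. Then $K_i=B_{i,j}K_j$ for $i\leq j$, and $K_j=T(k_j)$ with $k_j=\tau_j^{-1}k_0(\cdot/\tau_j)$, for a smooth probability density $k_0$ supported in $[2,4]$. The operators
$$
H_j=G(1-K_j^3),\qquad D_j=K_{j+1}G(1-B_j^3),\qquad\Lambda_{i,j}=K_j^2G(1-B_{i,j}^3)
$$
have densities with values in $[0,1]$. These are supported in $[0,12\tau_j]$ for $H_j$ and $D_j$, and in $[0,12\tau_i]$ for $\Lambda_{i,j}$. The definitions give
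\begin{equation}\label{EqAlgebra}
H_j-H_{j+1}=K_{j+1}D_jK_{j+1},\qquad K_j\Lambda_{i,j}=H_i-H_j,\qquad\Lambda_{i,j+1}=B_j\Lambda_{i,j}+D_jK_{j+1}.
\end{equation}

\subsection{Kernels at a given scale.}\label{SubSize}
We measure distances in $\wE$ by $|t-t'|+\rho(x,x')$. By (A1), balls of radius $r$ have measure $\lesssim r^Q$. A function $A$ on $\wE^p$ is said to be $O_j(b)$ if, for every $N$,
$$
|A(z_1,\dots,z_p)|\lesssim_Nb\,\tau_j^{-(p-1)Q}\big(1+\operatorname{diam}(z_1,\dots,z_p)/\tau_j\big)^{-N}.
$$
The integral of $|A|$ over all variables but one is then $\lesssim b$. We identify operators with their kernels. The next lemma is proved in Appendix \ref{AppKernels}.

\begin{lem}\label{LemKernels}
\begin{enumerate}
\item[(i)] If $\int(1+r/\tau_j)^N|a|(dr)\lesssim_Nb$ for all $N$, then $B_jT(a)$ and $K_jT(a)$ are $O_j(b)$. If $a$ has a density with $|a(r)|\lesssim_Nb\tau_j^{-1}(1+r/\tau_j)^{-N}$ and $\eps\asymp\tau_j$, then $P_\eps T(a)=O_j(b)$.
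\item[(ii)] Let $A=O_i(b)$ and $j\leq i$. Applying a kernel $O_j(1)$ to each variable of $A$ gives a function that is $O_j(b)$.
\item[(iii)] For $0<\beta<1$ one has $\|(1-P_\eps)P_r\|_{L^\infty\to L^\infty}\lesssim(\eps/r)^\beta$, and $(1-P_\eps)K_j=O_j((\eps/\tau_j)^\beta)$ for $\eps\lesssim\tau_j$.
\end{enumerate}
\end{lem}

\subsection{Local expansion of symmetric kernels.}\label{SubGain}
For a kernel on $\wE^2$ set
$$
A^\dagger\big((t,x),(t',y)\big)=A\big((-t',y),(-t,x)\big),\qquad A^{\sym}=\tfrac12(A+A^\dagger),\qquad A^{\anti}=\tfrac12(A-A^\dagger).
$$
Then $(AA')^\dagger=A'^\dagger A^\dagger$ and $T(a)^\dagger=T(a)$. For a kernel of the form $A(t-t';x,y)$, the operation $\dagger$ exchanges $x$ and $y$.

\begin{lem}\label{LemGain}
Let $\sigma=O_i(1)$ be invariant under time translations, with $\sigma^\dagger=\sigma$, and let $b=\sigma1\in L^\infty(E)$. For $j\leq i$ and $0<\beta<1$,
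$$
B_{j,i}\,\sigma\,B_{j,i}-K_j\,b\,K_j=O_j\big((\tau_i/\tau_j)^\beta\big).
$$
\end{lem}

\begin{proof}
Both terms are $O_j(1)$, by Lemma \ref{LemKernels}. We may therefore assume $i\geq j+2$. By taking a geometric mean, it suffices to bound the difference pointwise by $\tau_i\tau_j^{-1-Q}$.

We have $B_{j,i}=T(a)$ with $a$ supported in $[\tau_j,4\tau_j]$, $|a|\lesssim\tau_j^{-1}$ and $|a'|\lesssim\tau_j^{-2}$. Fix $z,z'$ and set $g=B_{j,i}(z,\cdot)$ and $f=B_{j,i}(\cdot,z')$. The quantity to bound is the scalar product $\langle g,(\sigma-K_ibK_i)f\rangle$ in $L^2(\wE)$. By (A2) and the spectral theorem, $\|p_r(x,\cdot)\|_2+r\|Lp_r(x,\cdot)\|_2\lesssim r^{-\nu/4}$. Hence
\begin{equation}\label{EqTest}
\|f\|_2+\tau_j\|\partial_tf\|_2+\tau_j\|Lf\|_2\lesssim\tau_j^{-Q/2},
\end{equation}
and the same holds for $g$.

We have $\|(1-K_i)f\|_2\lesssim\tau_i(\|\partial_tf\|_2+\|Lf\|_2)$, and likewise for the adjoint of $K_i$. So we can replace $K_ibK_i$ by $b$. Next write
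$$
\langle g,\sigma f\rangle=\iint\big\langle g(t),\sigma(r)f(t-r)\big\rangle drdt.
$$
Schur's test gives $\int|r|\,\|\sigma(r)\|_{L^2\to L^2}dr\lesssim\tau_i$. So we can replace $f(t-r)$ by $f(t)$, at a cost $\tau_i\|g\|_2\|\partial_tf\|_2$.

The kernel $\bar\sigma=\int\sigma(r)dr$ on $E^2$ is symmetric, with $\bar\sigma1=b$ and
$$
|\bar\sigma|\lesssim_N\tau_i^{-\nu/2}\sum_{l\geq0}2^{-lN}\mathbf 1_{\rho\leq2^l\tau_i}.
$$
At each fixed time, symmetry, the Cauchy--Schwarz inequality and (A3) give
$$
\big|\langle g,(\bar\sigma-b)f\rangle\big|=\frac12\Big|\iint\bar\sigma(x,y)\big(g(x)-g(y)\big)\big(f(x)-f(y)\big)\Big|\lesssim\tau_i\langle g,Lg\rangle^{1/2}\langle f,Lf\rangle^{1/2}.
$$
Integrate in time and use \eqref{EqTest}.
\end{proof}

\section{Effective nonlinearities and the local solution theory}\label{SecLocal}

This section is deterministic. We write \eqref{EqMain} as $\LL u=F(u)$, where
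$$
F(u)=\zeta+\NN(u),\qquad\NN(u)=P_\eps\big(-\lambda(P_\eps u)^3+cP_\eps u\big),\qquad c=\sum_{n=1}^{n_0}\lambda^nc^n.
$$
For now the $c^n$ are arbitrary elements of $L^\infty(E)$. The distribution $\zeta$ is either zero or a realization of $\sqrt2\xi$ for which all $K_j\zeta$ and $P_\eps H_j\zeta$ are locally bounded.

\subsection{Effective nonlinearities.}
Let $\mathcal A(\varphi)=\sum_n\lambda^n\sum_m\mathcal A^{n,m}(\varphi,\dots,\varphi)$ be a formal series in $\lambda$. We assume that $\mathcal A^{n,m}$ is symmetric and $m$-linear, that it vanishes for $m>2n+1$, and that the term of order zero does not depend on $\varphi$. For a linear operator $\Gamma$, the equation
$$
\mathcal A[\Gamma](\varphi)=\mathcal A\big(\varphi+\Gamma\mathcal A[\Gamma](\varphi)\big)
$$
determines a unique series $\mathcal A[\Gamma]$ of the same type. Write $K\mathcal AK$ for $\varphi\mapsto K\mathcal A(K\varphi)$. Uniqueness gives
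$$
\mathcal A[\Gamma][\Gamma']=\mathcal A[\Gamma+\Gamma'],\qquad(K\mathcal AK)[\Gamma]=K\,\mathcal A[K\Gamma K]\,K.
$$
Solving order by order shows that $\mathcal A[\Gamma]^{n,m}$ is a finite linear combination of \emph{trees}. A tree is a composition of vertices $\mathcal A^{n_v,m_v}$ joined by edges $\Gamma$, with
\begin{equation}\label{EqTree}
n=\sum_vn_v,\qquad m-1=\sum_v(m_v-1).
\end{equation}
The tree with one vertex is $\mathcal A^{n,m}$, and we call the others \emph{nontrivial}.

Set $F_j=F[H_j]$, $\Phi_j=K_jF_jK_j$ and $\Psi_j=K_{j+1}F_jK_{j+1}$. By \eqref{EqAlgebra},
\begin{equation}\label{EqFlow}
\Psi_j=\Phi_{j+1}[D_j],\qquad\Phi_{j+1}=\Psi_j[-D_j],\qquad\Phi_j=B_j\Psi_jB_j.
\end{equation}
The map $\Phi_j^{n,m}$ has a kernel on $\wE^{1+m}$. Its output at time $t$ depends only on its inputs at times in $[t-C_n\tau_j,t]$. We set
$$
\|\Phi_j^{n,m}\|_I=\sup_{z\in I\times E}\int|\Phi_j^{n,m}(z,z_1,\dots,z_m)|\,dz_1\cdots dz_m.
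$$

Consider the formal series
\begin{equation}\label{EqZ}
Z^\infty=H_0F_0(0),\qquad z_j^\infty=\Lambda_{0,j}F_0(0).
\end{equation}
Since $F_0=F_j[H_0-H_j]$, we have $F_0(0)=F_j(K_jz_j^\infty)$. So \eqref{EqAlgebra} gives
\begin{equation}\label{EqZj}
Z^\infty=K_jz_j^\infty+H_jF_j(K_jz_j^\infty),\qquad z_{j+1}^\infty=B_jz_j^\infty+D_j\Phi_{j+1}(z_{j+1}^\infty),\qquad z_0^\infty=0.
\end{equation}
We denote by $Z,z_j,\bar\Phi_j,\bar\Psi_j$ the sums of the terms of order at most $n_0$ in $Z^\infty,z_j^\infty,\Phi_j,\Psi_j$, for the actual value of $\lambda$. The truncation error in \eqref{EqZj} is
$$
o_j=B_jz_j+D_j\bar\Phi_{j+1}(z_{j+1})-z_{j+1}.
$$

\subsection{The local solution theory.}
Fix a time $s$, a scale $J$ and numbers $R>0$ and $0<\vartheta<1$. For $j\geq J$ set
$$
R_j=R(\tau_j/\tau_J)^{-\alpha},\qquad\vartheta_j=\vartheta(\tau_j/\tau_J)^\gamma.
$$
Let $C_0$ be a large constant depending only on $n_0$, and let $W=[s-2C_0\tau_J,s+\tau_J]$. The \emph{data} of the equation are the families
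$$
\DD_j=\bigg(\Big(\frac{\tau_jR_j^{m-1}}{\vartheta_j^n}\,\Phi_j^{n,m}\Big)_{n\leq n_0,\,m},\ \frac{z_j}{R_j},\ \frac{o_j}{R\vartheta_j}\bigg),\qquad j\geq J.
$$
We write $\|\DD_j\|$ for the largest of the norms $\|\cdot\|_W$ of the components.

\begin{prop}\label{PropLocal}
For every $A$ there are $\vartheta_0$ and $C$ such that the following holds for $\vartheta\leq\vartheta_0$. Assume $\sup_{j\geq J}\|\DD_j\|\leq A$, $\|v_0\|\leq R$ and $\tau_J\|f\|\leq R$. Let $u=Z+v$ solve
$$
\LL u=F(u)+f\quad\text{on }[s,s+\tau_J],\qquad v(s)=v_0.
$$
Then $\|v\|\leq CR$. For two such problems, possibly with different $\eps$, $c$ and $\zeta$,
\begin{equation}\label{EqStability}
\|v-v'\|\leq C\Big(\|v_0-v_0'\|+\tau_J\|f-f'\|+R\,\delta\Big),\qquad\delta:=\sup_{j\geq J}\,(\tau_j/\tau_J)^{\gamma/2}\|\DD_j-\DD_j'\|.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. A system indexed by scales.} Let $I=[s-C_0\tau_J,s+\tau_J]$. Consider a source $h=\delta_s\otimes h_0+\mathbf 1_{[s,s+\tau_J]}h_1$ with $|h|:=\|h_0\|+\|h_1\|_1\leq A'R$, where $A'$ is fixed in Step 3. The unknowns are functions $(d_j,r_j)_{j\geq J}$ on $I\times E$, extended by zero to earlier times, with norm
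$$
\sup_{j\geq J}\max\Big(R^{-1}\|d_j\|,\ R^{-1}\vartheta_j^{-1/2}\|r_j\|_1\Big).
$$
Set $\varphi_j=z_j+\Lambda_{J,j}h+d_j$ and $f_j=\bar\Phi_j(\varphi_j)+r_j$, and
\begin{align*}
a_j&=D_j\big(f_{j+1}-\bar\Phi_{j+1}(z_{j+1})\big)+o_j,\\
b_j&=\bar\Phi_{j+1}(\varphi_{j+1})-\bar\Psi_j\big(\varphi_{j+1}-D_j(f_{j+1}+K_{j+1}h)\big).
\end{align*}
We solve on $I$ the system
\begin{equation}\label{EqSystem}
d_J=0,\qquad d_{j+1}=B_jd_j+a_j,\qquad r_j=B_j(r_{j+1}+b_j).
\end{equation}

On the unit ball, $\|\varphi_j-z_j\|\lesssim R$ and $\|\varphi_j\|\lesssim R_j$. By \eqref{EqTree} and \eqref{EqFlow}, the $\Psi_j^{n,m}$ obey the same bounds as the $\Phi_j^{n,m}$, up to constants. So on functions of size $\lesssim R_j$ the maps $\bar\Phi_{j+1}$ and $\bar\Psi_j$ are of size $\lesssim R_j/\tau_j$ and have Lipschitz constant $\lesssim\vartheta_j/\tau_j$. As $\|D_jg\|\leq\min(12\tau_j\|g\|,\|g\|_1)$, we get
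$$
\|a_j\|\lesssim R\vartheta_j^{1/2}.
$$
If one removes $r_{j+1}+K_{j+1}h$ from $b_j$, all terms of order at most $n_0$ in $\lambda$ cancel, by the second identity in \eqref{EqFlow}. What is left is a finite sum of trees of size $\lesssim\vartheta_j^{n_0+1}R_j/\tau_j$. Restoring this term changes $b_j(t)$ by at most
$$
C\frac{\vartheta_j}{\tau_j}\int_{t-C\tau_j}^t\big\|(r_{j+1}+K_{j+1}h)(t')\big\|dt'.
$$
Since $n_0\gamma\geq1+\alpha$, it follows that
$$
\|B_jb_j\|_1\lesssim\frac{\tau_J}{\tau_j}R_j\vartheta_j^{n_0+1}+R\vartheta_j\lesssim R\vartheta_j.
$$

Freeze $a_j$ and $b_j$, and solve \eqref{EqSystem} for $d$ starting from $j=J$ and for $r$ starting from $j=\infty$. The result satisfies $\|d_j\|\leq\sum_i\|a_i\|$ and $\|r_j\|_1\leq\sum_{i\geq j}\|B_ib_i\|_1$. This defines a map from the unit ball into the ball of radius $C\vartheta^{1/2}$. All the expressions are sums of multilinear terms, so the same estimates apply to differences. They show that the map is $C\vartheta^{1/2}$-Lipschitz in $(d,r)$ and Lipschitz in $h/R$. A change of data changes $\|a_j\|$ and $\|B_jb_j\|_1$ by at most $CR\vartheta_j\max_{i=j,j+1}\|\DD_i-\DD_i'\|$, so the map is also Lipschitz for the distance $\delta$. For small $\vartheta$ we obtain a fixed point, which is Lipschitz in $h/R$ and in the data. By causality of the Picard iterates, it does not depend on $h$ before time $s$.

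\smallskip
\emph{Step 2. The equation that it solves.} The identities below hold on $I$ minus an initial interval whose length is a fixed multiple of $\tau_J$. We choose $C_0$ so that they hold on $[s-20\tau_J,s+\tau_J]$. From \eqref{EqAlgebra} and \eqref{EqSystem},
\begin{equation}\label{EqPhi}
\varphi_{j+1}=B_j\varphi_j+D_j(f_{j+1}+K_{j+1}h).
\end{equation}
Hence $B_jb_j=B_j\bar\Phi_{j+1}(\varphi_{j+1})-\bar\Phi_j(\varphi_j)$, and so $f_j=B_jf_{j+1}$.

As $K_{j+1}d_{j+1}-K_jd_j=K_{j+1}a_j$, we can define
$$
v=H_Jh+\lim_jK_jd_j,\qquad u=Z+v,
$$
where the limit is uniform. We now let $j\to\infty$ with $\eps$ fixed. The terms of positive order in $F_0(0)$ are locally bounded. So \eqref{EqZj} shows that $u_j:=K_j\varphi_j+H_j\zeta$ differs from $u$ by a uniformly bounded function that tends to zero for $\|\cdot\|_1$. Moreover $F_j(\varphi)=\zeta+\NN[H_j](\varphi+H_j\zeta)$, and every nontrivial tree of $\NN[H_j](u_j)$ contains an operator $H_j$ acting on a bounded function. Thus
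$$
\bar\Phi_j(\varphi_j)=K_jF(u_j)+O(\tau_j),\qquad\|f_j-K_jF(u)\|_1\to0.
$$
Since $f_i=B_{i,j}f_j$, this gives $f_i=K_iF(u)$ for all $i\geq J$. Apply $K_{j+1}$ to \eqref{EqPhi} and sum over $j$. We find $u=K_Jz_J+H_J(F(u)+h)$. This means that, in the mild sense and up to time $s+\tau_J$,
$$
\LL u=F(u)+h-g,\qquad g:=K_J^2f_J-\LL K_Jz_J.
$$
Here $\LL K_J=T(k_J')$, and we used that $K_J^3h$ vanishes before time $s+6\tau_J$.

\smallskip
\emph{Step 3. Choice of the source.} On $[s,s+\tau_J]$ the function $g$ involves $f_J$ only at times before $s$, so it does not depend on $h$. Neither does $v(s-)$. Compute both with $h=0$. This gives $\|v(s-)\|\leq R$ and $\tau_J\|g\|\lesssim_AR$. Now take $h_0=v_0-v(s-)$ and $h_1=f+g$, which fixes $A'$. Then $u$ is the solution in the statement. Both estimates follow from Step 1.
\end{proof}

\section{Renormalization}\label{SecRenorm}

From now on $\zeta=\sqrt2\xi$. We introduce the auxiliary mass in Section \ref{SubMass}. In Section \ref{SubCumulants} we choose the functions $c^n$ and bound the cumulants of the kernels $\Phi_j^{n,m}$. We deduce bounds on the data in Section \ref{SubPathwise}.

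\subsection{Adding a mass.}\label{SubMass}
For $0\leq M\leq M_j:=1/(24\tau_j)$ set
$$
G^M=T(e^{-Mr}dr),\qquad H_j^M=H_j(1+MH_j)^{-1},\qquad\Phi_j^M=K_jF[H_j^M]K_j.
$$
The $l$-th term of the Neumann series for $(1+MH_j)^{-1}$ is $T(a)$, with $a$ supported in $[0,12l\tau_j]$ and of total variation at most $(12M\tau_j)^l\leq2^{-l}$. A direct computation gives
$$
H_j^M-H_{j+1}^M=K_{j+1}D_j^MK_{j+1},\qquad G^{M_j}-H_j^{M_j}=K_j\widetilde D_jK_j,
$$
where $D_j^M=D_j(1+MH_j)^{-1}(1+MH_{j+1})^{-1}$ and $\widetilde D_j=K_jG^{M_j}(1+M_jH_j)^{-1}$. Therefore
\begin{equation}\label{EqFlowMass}
\Phi_j^M=B_j\,\Phi_{j+1}^M[D_j^M]\,B_j,\qquad K_jF[G^{M_j}]K_j=\Phi_j^{M_j}[\widetilde D_j].
\end{equation}
By Lemma \ref{LemKernels}(i),
\begin{equation}\label{EqEdges}
D_j^M=O_j(\tau_j),\qquad\widetilde D_j=O_j(\tau_j),\qquad D_j^M-D_j=O_j(M\tau_j^2).
\end{equation}
When $\eps\asymp\tau_j$, the operator $P_\eps H_j^M$ satisfies the same two bounds as $D_j^M$. The next lemma expresses reversibility and is proved in Appendix \ref{AppReversible}.

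\begin{lem}\label{LemReversible}
For all $\eps,M>0$, all $n$ and any choice of the functions $c^1,\dots,c^{n_0}$, the operator $\EE\,F[G^M]^{n,1}$ is invariant under $\dagger$.
\end{lem}

\subsection{Bounds on cumulants.}\label{SubCumulants}
Let $\ba=((n_1,m_1),\dots,(n_k,m_k))$ be a list of indices, and let $\eps_1,\dots,\eps_k\in[\eps/2,\eps]$. Denote by $C_j^M(\ba)$ the joint cumulant of the $k$ kernels $(\Phi_j^M)^{n_l,m_l}$, where the $l$-th kernel is built with the cutoff $\eps_l$. It is a function of $k+\sum m_l$ points of $\wE$. Set
$$
s(n,m)=-1+(m-1)\bar\alpha+n\bar\gamma,\qquad|\ba|=(k-1)Q+\sum_ls(n_l,m_l).
$$

\begin{prop}\label{PropCumulants}
There are functions $c_\eps^n$, independent of $M$, with $c_\eps^n=0$ for $n\bar\gamma>1$ and $\|c_\eps^n\|\lesssim\eps^{-1+n\bar\gamma}$, for which the following holds. For every list $\ba$ there is $\theta>0$ such that, for $j\leq j_\eps$ and $0\leq M\leq M_j$,
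\begin{enumerate}
\item[(a)] $C_j^M(\ba)=O_j(\tau_j^{|\ba|})$;
\item[(b)] $C_j^M(\ba)-C_j^0(\ba)=O_j(M\tau_j^{|\ba|+1})$;
\item[(c)] changing the cutoffs within $[\eps/2,\eps]$ changes $C_j^M(\ba)$ by $O_j\big((\eps/\tau_j)^\theta\tau_j^{|\ba|}\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on the weight $w(\ba)=\sum_l(4n_l-m_l)$. By \eqref{EqTree}, the weight of a tree with $V$ vertices exceeds the total weight of its vertices by $V-1$. Only the index $(0,0)$ has weight zero, and its kernel is $K_j\zeta$. So the only nonzero cumulant of weight zero is $2K_jK_j^*=O_j(1)$. It has $|\ba|=\bar\gamma-\kappa<0$ and does not depend on $M$ or on the cutoffs.

The function $c^n$ will be chosen when we treat the list $((n,1))$, of weight $4n-1$. Every nontrivial tree that contains $c^n$ has a larger weight. The one-vertex tree is deterministic and does not contribute to cumulants with $k\geq2$. So the induction is not circular. Fix $\ba$ with $w(\ba)>0$.

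\smallskip
\emph{Step 1. From one scale to the next.} For $j<j_\eps$, expand each entry in trees with \eqref{EqFlowMass}. This gives
$$
C_j^M(\ba)=B_j^\otimes C_{j+1}^M(\ba)+\sigma_j^M,
$$
where $B_j^\otimes$ applies $B_j$ or its transpose to each variable, and $\sigma_j^M$ collects the terms with at least one nontrivial tree. We claim that $\sigma_j^M$ satisfies (a), (b) and (c).

By the Leonov--Shiryaev formula \cite{LS}, the joint cumulant of $k$ products is a sum over the partitions of their factors that connect the $k$ products. Each partition contributes the product of the cumulants of its blocks. Here the factors are the vertices, and every block has weight less than $w(\ba)$. By (a), the cumulant of a block is bounded pointwise by $\prod_v\tau_j^{s(n_v,m_v)-m_vQ}$, with rapid decay in the diameter of the block at scale $\tau_j$. The blocks and the edges connect all the points, so their product decays rapidly in the diameter of all the points. Each edge has pointwise size $\tau_j^{1-Q}$ and brings two integration variables, hence a factor $\tau_j^{1+Q}$. By \eqref{EqTree}, for a tree of index $(n,m)$ with $V$ vertices,
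$$
\sum_v\big(s(n_v,m_v)-m_vQ\big)+(V-1)(1+Q)=s(n,m)-mQ.
$$
This proves (a) for $\sigma_j^M$, even before the outer operators $B_j$ are applied. For (b) and (c), change one block or one edge at a time and use the induction hypothesis and \eqref{EqEdges}.

\smallskip
\emph{Step 2. The last scale.} For $j=j_\eps$ we expand $F[H_j^M]$ in trees whose vertices are the terms of $F$. A vertex other than $\zeta$ is a single point of $\wE$, with coefficient $-1$ or $c^n$. This coefficient is $\lesssim\tau_j^{s(n_v,m_v)}$, since $s(1,3)=0$. Such points are joined by kernels $P_{2\eps_l}H_j^M=O_j(\tau_j)$, and the outer legs are $P_{\eps_l}K_j=O_j(1)$. By Wick's formula the cumulant is a sum over the pairings of the noises that connect the $k$ trees. Two noises smoothed by kernels $O_j(1)$ have covariance $O_j(1)$, which is pointwise of size $\tau_j^{-Q}\leq\tau_j^{2s(0,0)}$. The count of Step 1 therefore gives (a) and (b), and at this scale (c) follows from (a).

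We define $\sigma_{j_\eps}^M$ as this cumulant. For $\ba=((n,1))$ we leave out the one-vertex tree, which is $K_jP_\eps c^nP_\eps K_j$ at scale $j$. Apart from this term,
\begin{equation}\label{EqSum}
C_j^M(\ba)=\sum_{i=j}^{j_\eps}B_{j,i}^\otimes\,\sigma_i^M.
\end{equation}

\smallskip
\emph{Step 3. The convergent cumulants.} By Lemma \ref{LemKernels}(ii) we can sum the bounds in \eqref{EqSum}. This proves (b) when $|\ba|>-1$. It proves (a) and (c), with $\theta<|\ba|$, when $|\ba|>0$.

If $k\geq2$, then some $n_l$ is positive and $|\ba|\geq2\bar\gamma-\kappa>0$. Let $\ba=((n,m))$. If $m$ is even the kernel is odd in $\zeta$ and has mean zero. If $m\geq3$ then $|\ba|>0$, except for $(n,m)=(1,3)$. That kernel is a single point with four legs $P_\eps K_j$, and Lemma \ref{LemKernels}(iii) gives the claim. The only case left is
$$
\ba=((n,1)),\qquad e:=|\ba|=-1+n\bar\gamma\in(-1,0).
$$
We drop $\ba$ from the notation and take $\eps_1=\eps$. Note that (b) is already proved in this case, because the omitted term does not depend on $M$. When we compare two cutoffs, the last scales may differ by one. The terms with $i\geq j_\eps$ then need not be matched, since $\eps/\tau_i\asymp1$ for them.

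\smallskip
\emph{Step 4. The symmetric part.} The kernels $\sigma_i^0=O_i(\tau_i^e)$ are invariant under time translations and do not involve $c^n$. Define
\begin{equation}\label{EqCounter}
b_i=(\sigma_i^0)^{\sym}1,\qquad c_\eps^n=-\sum_{i=0}^{j_\eps}b_i.
\end{equation}
Then $\|b_i\|\lesssim\tau_i^e$ and $\|c_\eps^n\|\lesssim\eps^e$. We have
$$
(C_j^0)^{\sym}=\sum_{i=j}^{j_\eps}\Big(B_{j,i}(\sigma_i^0)^{\sym}B_{j,i}-K_jb_iK_j\Big)-\sum_{i<j}K_jb_iK_j+K_j\big(P_\eps c^nP_\eps-c^n\big)K_j.
$$
Pick $\beta\in(-e,1)$. By Lemmas \ref{LemGain} and \ref{LemKernels}, the three terms are $O_j$ of
$$
\sum_{i\geq j}(\tau_i/\tau_j)^\beta\tau_i^e\lesssim\tau_j^e,\qquad\sum_{i<j}\tau_i^e\lesssim\tau_j^e,\qquad(\eps/\tau_j)^{\beta+e}\tau_j^e.
$$
This gives (a) for $(C_j^0)^{\sym}$. The first two terms are linear in the $\sigma_i^0$, so a change of cutoff inserts a factor $(\eps/\tau_i)^\theta$ in both sums. This gives (c) for $\theta<\beta+e$.

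\smallskip
\emph{Step 5. The antisymmetric part.} By Lemma \ref{LemReversible} and \eqref{EqFlowMass}, the kernel $\EE\,\Phi_j^{M_j}[\widetilde D_j]^{n,1}$ is invariant under $\dagger$. It is the sum of $C_j^{M_j}$ and of the expectations of nontrivial trees. These expectations satisfy (a) and (c) by the argument of Step 1. So $(C_j^{M_j})^{\anti}$ satisfies (a) and (c).

Next consider
$$
\Delta_j^M:=C_j^M-C_j^0=\sum_{i=j}^{j_\eps}B_{j,i}(\sigma_i^M-\sigma_i^0)B_{j,i}.
$$
It satisfies (a), by (b). A change of cutoff changes $\sigma_i^M-\sigma_i^0$ by $O_i$ of
$$
\tau_i^e\min\big(\tau_i/\tau_j,(\eps/\tau_i)^\theta\big)\leq\tau_i^e(\tau_i/\tau_j)^\beta(\eps/\tau_i)^{\theta(1-\beta)}.
$$
For $\beta$ close to $1$ we have $\beta+e>\theta(1-\beta)$. Summing over $i$ then gives (c) for $\Delta_j^M$, with exponent $\theta(1-\beta)$. The identity
$$
C_j^M=(C_j^0)^{\sym}+(C_j^{M_j})^{\anti}-(\Delta_j^{M_j})^{\anti}+\Delta_j^M
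$$
closes the induction.
\end{proof}

\subsection{Pathwise bounds.}\label{SubPathwise}
We keep these functions $c_\eps^n$ for the rest of the article, and set $X=H_0\zeta$.

\begin{prop}\label{PropPathwise}
Let $I$ be a compact interval. There are random variables $\Theta_\eps\geq1$, bounded in every $L^p(\Omega)$ uniformly in $\eps$, such that for all $j\geq0$ and $n\leq n_0$,
\begin{gather}
\|\Phi_j^{n,m}\|_I\leq\Theta_\eps\tau_j^{-1+(m-1)\alpha+n\gamma},\label{EqData1}\\
\|z_j\|_I+\|K_jZ\|_I\leq\Theta_\eps\tau_j^{-\alpha},\qquad\|o_j\|_I\leq\Theta_\eps\tau_j^\gamma,\qquad\|K_j(Z-X)\|_I\leq\Theta_\eps\tau_j^{-(\alpha-\gamma)_+},\label{EqData2}\\
\|Z-X\|_I\leq\Theta_\eps\eps^{-\alpha},\qquad\|P_\eps X\|_I\leq\Theta_\eps\eps^{-\bar\alpha}.\label{EqData3}
\end{gather}
For $m=2n+1$ one can replace $\Theta_\eps$ in \eqref{EqData1} by a deterministic constant $A_0$ independent of $I$. For fixed $j$, the objects $\Phi_j^{n,m},z_j,o_j,K_jZ$ converge in probability for $\|\cdot\|_I$ as $\eps\to0$.
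\end{prop}

\begin{proof}
For a random field $\psi$ on $\wE$, H\"older's inequality and $B_j=O_j(1)$ give
\begin{equation}\label{EqKolmogorov}
\big\|\,\|B_j\psi\|_I\big\|_{L^p(\Omega)}\lesssim\tau_j^{-Q/p}\sup_z\|\psi(z)\|_{L^p(\Omega)}.
\end{equation}
The same holds for $K_j$.

Let $j<j_\eps$. The count in Step 1 above bounds the mean and the variance of the kernel of $\Psi_j^{n,m}$ at each point. This kernel is a polynomial in $\zeta$ of bounded degree. By Gaussian hypercontractivity its $L^p(\Omega)$ norm is $O_j(\tau_j^{s(n,m)})$. Apply \eqref{EqKolmogorov} to $\psi(z)=\int|\Psi_j^{n,m}(z,\cdot)|$. As $\Phi_j=B_j\Psi_jB_j$, we get
\begin{equation}\label{EqMoment}
\big\|\,\|\Phi_j^{n,m}\|_I\big\|_{L^p(\Omega)}\lesssim\tau_j^{s(n,m)-Q/p}.
\end{equation}
For the difference between two cutoffs in $[\eps/2,\eps]$, property (c) gives an extra factor $(\eps/\tau_j)^{\theta/2}$. So $\Phi_j^{n,m}$ is Cauchy as $\eps\to0$.

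By \eqref{EqAlgebra}, $P_\eps H_j\zeta=\sum_{i\geq j}K_{i+1}(P_\eps D_iK_{i+1}\zeta)$. The field in parentheses has variance $\lesssim\tau_i(\tau_i+\eps)^{-\nu/2}$. Since $0<\nu/4-1/2<\bar\alpha$, we obtain for large $p$
$$
\big\|\,\|P_\eps H_j\zeta\|_I\big\|_{L^p(\Omega)}\lesssim\sum_{i\geq j}\tau_i^{1/2-Q/p}(\tau_i+\eps)^{-\nu/4}\lesssim\min(\tau_j,\eps)^{-\bar\alpha}.
$$
The case $j=0$ is the bound on $P_\eps X$. For $j\geq j_\eps$, expand $F_j$ in trees. An edge costs $\tau_j$, a noise with its edge costs $\tau_j^{1+s(0,0)}$, and $\|c^n\|\lesssim\tau_j^{s(n,1)}$. Hence
\begin{equation}\label{EqUnsmoothed}
\big\|\,\|F_j^{n,m}\|_I\big\|_{L^p(\Omega)}\lesssim\tau_j^{s(n,m)}\qquad(n\geq1,\ j\geq j_\eps),
\end{equation}
where the norm now involves the total variation of the kernel. Together with \eqref{EqKolmogorov} for $K_j\zeta$, this proves \eqref{EqMoment} for all $j$.

The exponent $s(n,m)$ exceeds the exponent in \eqref{EqData1} by $(2n+1-m)(\bar\gamma-\gamma)/2$. For $m\leq2n$, take $p$ large and sum over $j$ to get \eqref{EqData1}. For $m=2n+1$ the trees have $n$ cubic vertices, $n-1$ edges and no other vertex, so $\|\Phi_j^{n,m}\|_I\leq A_0\tau_j^{n-1}$.

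We turn to $z_j$. We enlarge $I$ by a fixed amount and allow constants that are polynomial in the random constant of \eqref{EqData1}. We claim that the term of order $n$ in $z_j^\infty$ is $\lesssim\tau_j^{-\alpha+\min(n\gamma,\alpha)}$. Assume this for lower orders. A term of order $n$ in $\tau_j\Phi_j(z_j^\infty)$ comes from some $\Phi_j^{n',m}$, with arguments of orders $n_1,\dots,n_m$. Here $n'\geq1$ unless $n=0$. This term is bounded by $\tau_j$ to the power
$$
-\alpha+n'\gamma+\sum_l\min(n_l\gamma,\alpha)\geq-\alpha+\min(n\gamma,\alpha+\gamma).
$$
Since $n\gamma\neq\alpha$, summing the recursion \eqref{EqZj} proves the claim. The error $o_j$ consists of such terms with $n>n_0$, so it is $\lesssim\tau_j^\gamma$. The other bounds in \eqref{EqData2} follow from $K_jZ^\infty=K_j^2z_j^\infty+H_j\Phi_j(z_j^\infty)$, because $X$ is the term of order zero in $Z^\infty$. The bound on $Z-X$ follows from \eqref{EqZj} at $j=j_\eps$ and from \eqref{EqUnsmoothed}. Finally, $z_j$, $o_j$ and $K_jZ$ are polynomial expressions in finitely many $\Phi_i^{n,m}$, so they converge.
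\end{proof}

\section{Global dynamics}\label{SecGlobal}

We first prove an a priori bound, and then deduce Theorem \ref{ThmMain1}. We apply Proposition \ref{PropLocal} with
$$
A=A_0+1,\qquad\vartheta=\min\big(\vartheta_0,1/(20\lambda),1/2\big),\qquad R=R(J):=(\vartheta/\tau_J)^{1/2}.
$$
Let $\DD^\flat$ be the data of the equation with the same $\eps$ and with $\zeta=0$ and $c=0$. Its components with $m=2n+1$ are those of $\DD$, and its other components vanish. Proposition \ref{PropPathwise} gives
\begin{equation}\label{EqSmallNoise}
\sup_{j\geq J}\|\DD_j^\flat\|\leq A_0,\qquad\sup_{j\geq J}\|\DD_j-\DD_j^\flat\|\lesssim\Theta_\eps\tau_J^{\gamma/2}\lesssim\Theta_\eps R^{-\gamma}.
\end{equation}

\subsection{Coming down from infinity.}

\begin{prop}\label{PropDown}
There are $c_*,C>0$ with the following property. Let $f$ be bounded and let $u=Z+v$ solve $\LL u=F(u)+f$ on $[s_0,s_1]$. Set $R_*=\Theta_\eps^{1/\gamma}+\|f\|^{1/3}$, where $\Theta_\eps$ refers to $[s_0-1,s_1+1]$. If $\|v(s_0)\|+R_*\leq c_*\eps^{-1/2}$, then
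$$
\|v(t)\|\leq C\min\big(\|v(s_0)\|,(t-s_0)^{-1/2}\big)+CR_*\qquad(s_0\leq t\leq s_1).
$$
\end{prop}

\begin{proof}
Let $C_1$ be large and $c_1$ small. Suppose that $R=R(J)$ satisfies $C_1R_*\leq R\leq c_1\eps^{-1/2}$ and that $\|v(s)\|\leq R$. Let $v^\flat$ solve $\LL v^\flat=-\lambda P_\eps(P_\eps v^\flat)^3$ on $[s,s+\tau_J]$, with $v^\flat(s)=v(s)$. By \eqref{EqStability} and \eqref{EqSmallNoise},
$$
\|v-v^\flat\|\lesssim C_1^{-\gamma}R.
$$
Since $\lambda\vartheta\leq1/20$, Duhamel's formula gives $\|v^\flat\|\leq1.1R$. Set $M=\lambda R^2$, so that $M\tau_J=\lambda\vartheta$. With $y=P_\eps v^\flat$,
$$
(\LL+M)v^\flat=P_\eps(My-\lambda y^3)+M(1-P_{2\eps})v^\flat.
$$
One has $|My-\lambda y^3|\leq0.4MR$ for $|y|\leq1.1R$. Use Lemma \ref{LemKernels}(iii) with $\beta=1/2$ for the last term. This gives
$$
\|v^\flat(s+\tau_J)\|\leq e^{-\lambda\vartheta}\|v(s)\|+0.4(1-e^{-\lambda\vartheta})R+Cc_1R.
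$$
We can thus fix $C_1$ and $c_1$ such that $\|v\|\leq2R$ on $[s,s+\tau_J]$ and
$$
\|v(s+\tau_J)\|\leq e^{-\lambda\vartheta}\|v(s)\|+(1-e^{-\lambda\vartheta})R/2.
$$
The step can be repeated, and after a bounded number of steps $\|v\|\leq R/\sqrt2=R(J-1)$.

Start from the smallest $J$ with $R(J)\geq\max(\|v(s_0)\|,C_1R_*)$. Lower $J$ by one after each such series of steps, as long as $R(J-1)\geq C_1R_*$. If the level $J$ at time $t$ is not the last one, then $t-s_0\lesssim\tau_J$, that is $R(J)\lesssim(t-s_0)^{-1/2}$. The statement follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain1}.}
By \eqref{EqAlgebra},
$$
Z=K_0^3Z+\LL\sum_{j\geq0}K_{j+1}D_jK_{j+1}Z.
$$
Each term of the series converges as $\eps\to0$ and is $\lesssim\Theta_\eps\tau_j^{1-\alpha}$. This proves (i).

Fix $N$, and consider small $\eps,\eps'$ and initial conditions with $\|v_0\|,\|v_0'\|\leq N$. On the event $\{\Theta_\eps,\Theta_{\eps'}\leq N\}$, Proposition \ref{PropDown} bounds both solutions on $[0,T]$ by a constant $C_N$. Fix $J$, depending only on $N$, such that $R(J)\geq C_N$ and \eqref{EqSmallNoise} gives $\|\DD_j\|\leq A$. Apply \eqref{EqStability} on finitely many consecutive intervals. We obtain
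$$
\|v_\eps-v_{\eps'}'\|_{[0,T]}\lesssim_{N,T}\|v_0-v_0'\|+\max\delta,
$$
where the maximum is over these intervals. The data are bounded by $A$ and converge for each $j$. So $\max\delta$ tends to zero in probability on this event as $\eps,\eps'\to0$. The probability of the event tends to one as $N\to\infty$, uniformly in $\eps,\eps'$. This proves the convergence and the Lipschitz property.

The bound on $v$ follows from Proposition \ref{PropDown}, with $C_T=C\liminf\Theta_\eps^{1/\gamma}$ along a sequence for which the convergence is almost sure. Fatou's lemma gives the moments of $C_T$. \qed

\section{Back to the Gibbs measures}\label{SecMeasure}

We prove Theorem \ref{ThmMain2} in this section. For $f\in L^\infty(E)$, let $\mu_\eps^f$ be the probability proportional to $e^{\langle u,f\rangle}\mu_\eps$. Let $u=Z+v$ be the stationary solution of $\LL u=F(u)+f$ on $\RR$ with marginal $\mu_\eps^f$; see Appendix \ref{AppBasics}. We bound $v$ in Section \ref{SubStationary}, and then prove tightness, convergence and non-Gaussianity in turn.

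\subsection{A bound on stationary solutions.}\label{SubStationary}
Equation \eqref{EqMain} has no maximum principle, and Proposition \ref{PropDown} applies only below the level $\eps^{-1/2}$. We reach that level by convexity.

\begin{lem}\label{LemStationary}
For every $\eta>0$ there is $N$ with the following property. For every $b$, if $\eps\leq\eps_0(\eta,b)$ and $\|f\|\leq b$, then $\|v\|_{[-4,0]}\leq N(1+\|f\|^{1/3})$ with probability at least $1-\eta$.
\end{lem}

\begin{proof}
By Proposition \ref{PropDown} and \eqref{EqData3}, and since $\alpha<1/2$, it suffices to show that $w=u-X$ satisfies $\|w(-5)\|\leq2\eps^{-\alpha}$ with probability tending to one. All the pathwise bounds below hold with such a probability, uniformly for $\|f\|\leq b$. We have
$$
\LL w=\NN(u)+f+K_0^3\zeta.
$$
The interaction in $\mu_\eps^f$ is bounded below by $-\eps^{-C}$, and its mean under the Gaussian law $\mathcal N(L^{-1}f,L^{-1})$ is at most $\eps^{-C}$. By Jensen's inequality, the density of $\mu_\eps^f$ with respect to that law is at most $\exp(2\eps^{-C})$. Under the Gaussian law, $\|P_\eps u\|\lesssim\eps^{-\nu/4}\|P_{\eps/2}u\|_2$ has Gaussian tails on a scale polynomial in $1/\eps$. So $\EE\|P_\eps u(t)\|^3$ is polynomially bounded, and Duhamel's formula on $[-8,-7]$ gives $\|w(-7)\|\leq\eps^{-C'}$.

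Set $Y=\eps^{-\alpha}$ and $M=\lambda Y^2$. Then $\eps M$, $\|c\|/M$ and $\|P_\eps X\|_{[-7,0]}/Y$ tend to zero. Write $-\lambda y^3+cy=-\psi(y)+\chi(y)$, with
$$
\psi(y)=y\max(M,\lambda y^2)-cy,\qquad\chi(y)=y(M-\lambda y^2)_+.
$$
One has $\psi'\geq M/2$ and $|\chi|\leq0.4MY$. So on $[-7,0]$,
\begin{equation}\label{EqConvex}
\LL w=-P_\eps\psi(P_\eps w+P_\eps X)+g,\qquad\|g\|\leq MY/2,
\end{equation}
with $g=P_\eps\chi(P_\eps u)+f+K_0^3\zeta$. We regard $g$ as given. Let $w'$ solve \eqref{EqConvex} with $\psi(y)$ replaced by $(M-c)y$ and with $w'(-7)=0$. Then
$$
(\LL+M)w'=M(1-P_{2\eps})w'+P_\eps cP_\eps w'-P_\eps(M-c)P_\eps X+g.
$$
By Lemma \ref{LemKernels}(iii),
$$
\|w'\|\leq\big(C(\eps M)^{1/2}+\|c\|/M\big)\|w'\|+2\|P_\eps X\|+Y/2.
$$
Hence $\|w'\|+\|P_\eps X\|\leq Y$. As $\psi(y)=(M-c)y$ for $|y|\leq Y$, the function $w'$ solves \eqref{EqConvex} itself. The difference $d=w-w'$ satisfies
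$$
\tfrac12\partial_t\|d\|_2^2\leq-\big\langle d,(L+\tfrac M2P_{2\eps})d\big\rangle\leq-\tfrac M4\|d\|_2^2,
$$
by the spectral theorem and the smallness of $\eps M$. So $\|d\|_2$ and $\|P_\eps d\|$ are smaller than any power of $\eps$ on $[-6,0]$. Duhamel's formula on $[-6,-5]$ gives $\|d(-5)\|\leq1$.
\end{proof}

\subsection{Tightness and tails.}
We use the forward-backward decomposition of Lyons \& Zheng \cite{LZ}. Let $\mathcal I$ be the integral over $[s,t]$ of the drift of $u_k$. Then $u_k(t)-u_k(s)-\mathcal I$ is Gaussian with variance $2|t-s|$. By reversibility, so is $u_k(s)-u_k(t)-\mathcal I$. Subtracting gives $\EE(u_k(t)-u_k(s))^2\leq2|t-s|$. The variable
$$
u_k^j=\frac{\langle K_ju(0),e_k\rangle}{\int k_j(r)e^{-\ell_kr}dr}
$$
is an average of $u_k$ over $[-4\tau_j,0]$, so
\begin{equation}\label{EqLZ}
\EE\big(u_k(0)-u_k^j\big)^2\leq8\tau_j.
\end{equation}

Choose $\tau_j\asymp1/\ell_k$. By \eqref{EqData2}, Lemma \ref{LemStationary} and \eqref{EqLZ}, the event $\{|u_k|\leq C(\ell_k+\|f\|^{1/3})\}$ has $\mu_\eps^f$-probability at least $1/2$. For $f=ye_k$ we have $\mu_\eps(e^{yu_k})\,\mu_\eps^f(e^{-yu_k})=1$. Therefore \eqref{EqTails} holds for $\mu_\eps$ as soon as $\eps$ is small in terms of an upper bound on $|y|\ell_k$.

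Taking $y=\pm1/\ell_k$ gives
\begin{equation}\label{EqSecondMoment}
\mu_\eps(u_k^2)\lesssim\ell_k^2,
\end{equation}
uniformly in $k$ and in small $\eps$. So $\sum\ell_k^{-4}u_k^2$ has bounded expectation and the measures $\mu_\eps$ are tight on $\mathcal H$. Every limit point satisfies \eqref{EqTails}.

\subsection{Convergence.}
Now $f=0$. Let $u^0$ be the solution of \eqref{EqMain} with $u^0(0)=Z(0)$, extended by $Z$ to negative times. We compare $u$ with $u^0$, which converges by Theorem \ref{ThmMain1}. Given $\eta>0$, choose $N$ such that
$$
\mathcal G=\big\{\Theta_\eps\leq N,\ \|v(0)\|\leq N\big\}
$$
has probability at least $1-\eta$ for small $\eps$.

\smallskip
\emph{Step 1. An exact coupling.} We use the control that underlies the Bismut--Elworthy--Li formula \cite{EL}. Let $C\geq1$ be the constant of Proposition \ref{PropLocal}. Fix $J$, depending only on $N$, such that $R=R(J)\geq2CN$ and $\|\DD_j\|\leq A$ on $\mathcal G$. Write $\tau=\tau_J$. For $a\in[0,1]$ and a bounded source $h$ on $[0,\tau]\times E$, let $u^{a,h}$ solve $\LL u=F(u)+h$ from $Z(0)+av(0)$. For fixed $\eps$ it depends smoothly on $(a,h)$. Let $U_{r,t}^{a,h}$ be the propagator of the linearized equation, and consider the ordinary differential equation
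$$
\partial_ah^a(t)=-\tau^{-1}U_{0,t}^{a,h^a}v(0),\qquad h^0=0.
$$
On $\mathcal G$, estimate \eqref{EqStability} bounds the right hand side by $CN/\tau$ as long as $\tau\|h^a\|\leq R$. So the solution exists up to $a=1$, and $\tau\|h^1\|\leq R$. Moreover
$$
\partial_au^{a,h^a}(\tau)=U_{0,\tau}v(0)-\tau^{-1}\int_0^\tau U_{r,\tau}U_{0,r}v(0)\,dr=0.
$$

The restriction of the differential equation to $[0,t]$ involves only the past up to time $t$. Set $\tilde h(t)=h^1(t)$ if $0\leq t\leq\tau$ and this restriction has a solution up to $a=1$ that is bounded by $R/\tau$. Set $\tilde h(t)=0$ otherwise. Then $\tilde h$ is adapted and bounded by $R/\tau$. Let $\tilde u$ agree with $u$ up to time $0$ and solve $\LL\tilde u=F(\tilde u)+\tilde h$ afterwards. On $\mathcal G$ we have $\tilde u=u^0$ after time $\tau$. By Girsanov's theorem and the Cauchy--Schwarz inequality, every bounded functional $\mathcal F$ of the whole path satisfies
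\begin{equation}\label{EqGirsanov}
\EE|\mathcal F(\tilde u)|\leq C_N\big(\EE\,\mathcal F(u)^2\big)^{1/2},
\end{equation}
with $C_N$ independent of $\eps$.

\smallskip
\emph{Step 2. Time averages.} Fix $j$, and let $O$ be a Lipschitz function of finitely many $u_k^j$, with $|O|\leq1$. Let $O_l$ be its shift by the time $l\in\mathbb Z$; it depends on the path on $[l-4,l]$. Set
$$
A_T^+=\frac1T\sum_{l=1}^TO_l,\qquad A_T^-=\frac1T\sum_{l=1-T}^0O_l,\qquad q_T=\EE\big(A_T^+(u)-A_T^-(u)\big)^2.
$$
By stationarity, $q_T=4\EE A_T^+(u)^2-4\EE A_{2T}^+(u)^2$. Hence $\sum_{i\geq0}q_{2^i}\leq4$. We have $A_T^-(\tilde u)=A_T^-(u)$, and $|A_T^+(\tilde u)-A_T^+(u^0)|\leq10/T$ on $\mathcal G$. So \eqref{EqGirsanov}, with $\mathcal F=A_T^+-A_T^-$, gives
$$
\big|\EE A_T^+(u^0)-\EE O(u)\big|\leq2\eta+10/T+C_Nq_T^{1/2}.
$$
Average over $T=2^i$ for $0\leq i<n$:
$$
\Big|\frac1n\sum_{i<n}\EE A_{2^i}^+(u^0)-\EE O(u)\Big|\leq2\eta+\frac{20}n+\frac{2C_N}{\sqrt n}.
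$$
For fixed $n$ the first term converges as $\eps\to0$, by Theorem \ref{ThmMain1} and Proposition \ref{PropPathwise}. Let $n\to\infty$ and then $\eta\to0$. It follows that $\EE O(u)$ converges as $\eps\to0$. Since \eqref{EqLZ} is uniform in $\eps$, we can let $j\to\infty$. So the finite-dimensional marginals of $\mu_\eps$ converge. By tightness, $\mu_\eps$ converges to a measure $\mu$.

\subsection{Non-Gaussianity.}
The measure $\mu$ is invariant under $u\mapsto-u$. If it were Gaussian, \eqref{EqTails} would force $\mu=\delta_0$. Assume this is the case. The exponential bounds give $\mu_\eps(u_k^2)\to0$ for every $k$. With \eqref{EqSecondMoment}, this implies that for fixed $j$,
$$
\EE\|K_ju(0)\|_2^2\leq\sum_ke^{-4\tau_j\ell_k}\mu_\eps(u_k^2)\to0.
$$
Write $X=u-v-(Z-X)$. By Lemma \ref{LemStationary} and \eqref{EqData2}, the median of $\|K_jX(0)\|_2$ is then $\lesssim\tau_j^{-(\alpha-\gamma)_+}$, uniformly in $j$. As $K_jX(0)$ is Gaussian,
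\begin{equation}\label{EqContradiction}
\EE\|K_jX(0)\|_2^2\lesssim\tau_j^{-(1-3\gamma)_+}.
\end{equation}

On the other hand, $\iint p_r\to|E|$ as $r\to0$. By (A1) and (A2), for large $C$ and small $r$, a set $\{\rho\leq Cr\}$ of measure $\lesssim r^{\nu/2}$ carries half of this mass. The Cauchy--Schwarz inequality gives $\iint p_r^2\gtrsim r^{-\nu/2}$. The density of $K_jH_0$ equals one on $[4\tau_j,6]$, so for large $j$,
$$
\EE\|K_jX(0)\|_2^2\geq2\int_{4\tau_j}^6\iint p_r^2\,dr\gtrsim\tau_j^{-(1-\kappa)}.
$$
Since $(1-3\gamma)_+<1-\kappa$, this contradicts \eqref{EqContradiction}. The proof of Theorem \ref{ThmMain2} is complete. \qed

\appendix
\section{Appendix}

\subsection{Basics on the regularized equation.}\label{AppBasics}
The following facts on gradient systems are standard; see \cite{DPZ}. Fix $\eps>0$ and a bounded source $f$. The equation for $w=u-X$ has a nonlinearity that is a continuous polynomial from $L^2(E)$ to $L^\infty(E)$. So it has unique local mild solutions, which depend smoothly on the initial condition and on $f$. Young's inequality bounds $\langle w,\NN(w+X)\rangle$ from above by $C_\eps(1+\|P_\eps X\|^4)$, so the solutions are global.

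Let $\Pi$ be the projection on finitely many eigenfunctions, and let $f$ be independent of time. If $P_\eps$ is replaced by $P_\eps\Pi$, the equation splits into a finite-dimensional gradient diffusion and an independent Ornstein--Uhlenbeck process. It is then reversible for the corresponding Gibbs measure. As $\Pi$ increases, $P_\eps\Pi\to P_\eps$ in the operator norm from $L^2$ to $L^\infty$. The solutions and the densities converge, so $\LL u=F(u)+f$ is reversible for $\mu_\eps^f$.

\subsection{Proof of Lemma \ref{LemKernels}.}\label{AppKernels}
(i) In each case the kernel has the form $\tilde a(r)p_{r'}(x,y)$, where $r$ is the time difference, $r'\asymp r+\tau_j$ and $|\tilde a(r)|\lesssim_Nb\tau_j^{-1}(1+r/\tau_j)^{-N}$. Use (A2) and the inequality $1+\rho/\tau_j\lesssim(1+\rho/r')(1+r/\tau_j)$.

(ii) Let $y_l$ be the old variables and $z_l$ the new ones. One has
$$
1+\frac{\operatorname{diam}(z)}{\tau_j}\lesssim\Big(1+\frac{\operatorname{diam}(y)}{\tau_i}\Big)\prod_l\Big(1+\frac{\operatorname{diam}(z_l,y_l)}{\tau_j}\Big),
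$$
which gives the decay. The $p$ kernels contribute $\tau_j^{-pQ}$. Integrating $A$ over $y_2,\dots,y_p$ contributes $b$, and integrating over $y_1$ contributes $\tau_j^Q$.

(iii) We may assume $\eps\lesssim r$. Write $(1-P_\eps)P_r=P_{r/3}\big((1-P_\eps)P_{r/3}\big)P_{r/3}$. The spectral theorem gives $|p_{r+\eps}-p_r|\lesssim(\eps/r)r^{-\nu/2}$. A geometric mean with (A2) gives
$$
|p_{r+\eps}-p_r|\lesssim_N(\eps/r)^\beta r^{-\nu/2}(1+\rho/r)^{-N},
$$
and both claims follow. \qed

\subsection{Proof of Lemma \ref{LemReversible}.}\label{AppReversible}
The series $U=G^MF[G^M](0)$ is the formal stationary solution of $(\LL+M)U=F(U)$. Differentiating the definition of $F[G^M]$ at $\varphi=0$ gives
$$
\sum_n\lambda^nF[G^M]^{n,1}=\sum_{l\geq0}\mathcal W(G^M\mathcal W)^l,\qquad\mathcal W=P_\eps\big(c-3\lambda(P_\eps U)^2\big)P_\eps.
$$
The operation $\dagger$ reverses products, fixes $G^M$ and $P_\eps$, and reverses time in a multiplication operator. So it suffices to prove that the joint moments of $P_\eps U$, as formal series, are invariant under time reversal. Each coefficient of $P_\eps U(t)$ is the limit in every $L^p(\Omega;L^\infty(E))$ of the one obtained with $P_\eps\Pi$ in place of $P_\eps$. We may therefore work on the range of $\Pi$.

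Let $\lambda>0$ be so small that $\|c\|\leq M/2$. The finite-dimensional equation is then a gradient diffusion whose potential has Hessian at least $M/2$. Its stationary solution $U_\lambda$ is reversible. The sum $U^{\leq n}$ of the terms of order at most $n$ solves the same equation up to an error $\lambda^{n+1}\mathcal E(t)$, where $\mathcal E$ is stationary and has moments bounded uniformly in $\lambda$. By convexity,
$$
|U_\lambda(t)-U^{\leq n}(t)|\leq\lambda^{n+1}\int_{-\infty}^te^{-M(t-t')/2}|\mathcal E(t')|\,dt'.
$$
So the formal moments of $U$ are the asymptotic expansions, as $\lambda\to0$, of the moments of $U_\lambda$. They are therefore invariant under time reversal. \qed

\end{document}
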